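# Analytic shock development in several space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the shock development problem for systems of conservation laws in any space dimension, including the full compressible Euler equations. For analytic data, and without any symmetry, we continue the solution past a generic singularity of an extreme characteristic field. The continuation contains a Lax shock satisfying all the Rankine–Hugoniot conditions. The proof is a fixed-point argument of Cauchy–Kowalevskaya type.

## 1. Introduction

### 1.1. Motivation

A smooth compressible flow may steepen until its gradient becomes infinite. A shock of initially zero strength is then expected to emerge, and constructing it is the *shock development problem*. We study it for a system
$$\partial_tu+\partial_xf(z,u)+\operatorname{div}_yg(z,u)=0,\qquad z=(t,x,y)\in\mathbb R\times\mathbb R\times\mathbb R^n,\quad u\in\mathbb R^N,\tag{1.1}$$
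with $N\ge2$ and real-analytic fluxes. Classical solutions satisfy $\partial_tu+A\partial_xu+B\cdot\partial_yu=F$, where $A,B,F$ depend on $(z,u)$. We set $M(z,u,p)=A-p\cdot B$ and assume:

**(H)** Near $(z,u,p)=(0,\bar u,0)$, the matrix $M$ is diagonalizable, its eigenvalues $\lambda_0<\lambda_1<\dots<\lambda_m$ are real with constant multiplicities, and $\lambda_0$ is simple.

The shock will belong to the family $\lambda_0$. The case of the largest speed follows by changing $x$ into $-x$. We choose analytic matrices $L_j,R_j$ with
$$L_iR_j=\delta_{ij}\mathrm{Id},\qquad \sum R_jL_j=\mathrm{Id},\qquad M=\sum\lambda_jR_jL_j,$$
and we gather the blocks $j\geq1$ into $L'$ and $R'$.

The main example is the Euler system for mass, momentum and energy, with an analytic equation of state and sound speed $c_s>0$. With $\xi=(1,-p)$ and fluid velocity $\mathbf v$, its eigenvalues are $\mathbf v\cdot\xi$ and $\mathbf v\cdot\xi\pm c_s|\xi|$, so (H) holds.

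Following Alinhac [Al], we describe the singularity by $x=\varphi(t,X,y)$, $u=v(t,X,y)$, where $X$ labels characteristic hypersurfaces. The equations become
$$\varphi_t=\lambda_0,\qquad L_0\mathcal Dv=0,\qquad(\lambda_j-\lambda_0)L_jv_X+\varphi_XL_j\mathcal Dv=0\quad(j\ge1).\tag{1.2}$$
Here $\mathcal Dv=v_t+B\cdot v_y-F$, and the coefficients are evaluated at $(t,\varphi,y,v,\varphi_y)$.

**Definition 1.1.** An *analytic cusp* is an analytic solution of (1.2) near the origin such that, at the origin,
$$\varphi_X=\varphi_{XX}=0,\quad\varphi_{XXX}>0,\quad\varphi_{Xt}<0,\qquad \varphi=0,\quad\varphi_y=\varphi_{Xy}=0,\quad v=\bar u .$$
The set $\{\varphi_X=\varphi_{XX}=0\}$ is its *crease*.

The first group of conditions describes generic gradient blow-up, and the second fixes the coordinates. Beyond the crease the solution is three-valued. We must replace it by a weak solution with a jump across an unknown front $x=\sigma(t,y)$, on which
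$$\sigma_t[u]=[f]-\sigma_y\cdot[g].\tag{1.3}$$
As usual $[u]=u_+-u_-$, where $u_\pm$ is the trace from $\pm(x-\sigma)>0$.

### 1.2. Background

The formation of the singularity is well understood for the multidimensional Euler equations. We refer to Christodoulou [Ch1], Luk and Speck [LS], and Buckmaster, Shkoller and Vicol [BSV], and to [AS, SV] for the classical solution near the crease. Shocks already present in the data were constructed by Majda [Ma], uniformly in their strength by Francheteau and Métivier [FM], and in the analytic class by Harabetian [Ha].

Less is known about the passage from one regime to the other. Lebaud [Le] and Chen and Dong [CD] treated the one-dimensional $p$-system, and Yin and Zhu [YZ] multidimensional scalar laws. For the Euler equations, the problem was solved in spherical symmetry by Yin [Yi] and by Christodoulou and Lisibach [CL], and in azimuthal symmetry by Buckmaster, Drivas, Shkoller and Vicol [BDSV]. Without symmetry, Christodoulou [Ch2] solved the *restricted* problem, in which the entropy and vorticity created by the shock are neglected, so that (1.3) is not fully satisfied. To our knowledge, the unrestricted problem without symmetry has remained open, even for analytic data. We solve it in that class.

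Our method comes from Pierre's construction of analytic current-vortex sheets [Pi]. There the front is straightened by a lifting, and derivatives of the solution are taken as unknowns. A contraction is then obtained in a space of Baouendi–Goulaouic type [BG], whose norm allows an inverse square-root singularity at the edge of the domain of analyticity. No stability estimate and no Nash–Moser iteration is needed. Related weighted norms appear in [Wa], and [EFM, IKS] are recent works on analytic vortex layers and on conormal analyticity.

Two difficulties are specific to shock development. The solution has weak singularities on $m$ further unknown hypersurfaces, and it involves the two scales $x\sim t^{3/2}$ and $x\sim t$. We therefore use analyticity in $y$ and $\log t$ only, on a domain which winds more and more around $t=0$.

### 1.3. Reduction to fixed domains, lifting of the fronts

By the implicit function theorem, the crease is a graph $t=t_*(y)$, $X=X_*(y)$, with $\nabla t_*(0)=0$. We take $t-t_*(y)$ and $x-\varphi(t,X_*(y),y)$ as new coordinates. We then relabel $X$ so that $\varphi(0,X,y)=X^3$, and multiply $t$ by a positive function of $y$. This gives
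$$\varphi=X^3-tX+tX\,O(|t|+|X|).\tag{1.4}$$

By the Piola identities, these changes preserve the form (1.1) and its weak solutions, the new unknown being the new conserved density. They preserve (H) by the implicit function theorem. They also preserve (1.2): where $\varphi_X\ne0$, that system says that $u$ is a solution and that the level sets of $X$ are characteristic.

We use these coordinates from now on. A star denotes a value on the crease, for instance $L_j^*(y)=L_j(0,0,y,v(0,0,y),0)$. We put $\nu_j=\lambda_j^*(0)$, so that $0=\nu_0<\nu_1<\dots<\nu_m$.

Let $t>0$ and let $\varsigma=t^{-3/2}\sigma$ be small. By (1.4), the two extreme roots of $\varphi=\sigma$ are
$$X_\pm=\sqrt t\,h_\pm(\sqrt t,y,\varsigma),\qquad h_\pm=\pm1+\tfrac12\varsigma+O(\sqrt t)+O(\varsigma^2),\tag{1.5}$$
with $h_\pm$ analytic. For $x<\sigma$ we keep the branch $X<X_-$ of the cusp. For $x>\sigma$ we write $u=v+w$, where $v$ is taken on the branch $X>X_+$. Then $\partial_tw+A(u)\partial_xw+B(u)\cdot\partial_yw=S$, with
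$$S=F(u)-F(v)-\big(B(u)-B(v)\big)\cdot v_y-\varphi_X^{-1}\big(M(z,u,\varphi_y)-M(z,v,\varphi_y)\big)v_X .\tag{1.6}$$
Subscripts on $v$ and $\varphi$ always refer to the variables $(t,X,y)$. Let $x=\sigma_j(t,y)$, $1\le j\le m$, be the unknown $\lambda_j$-characteristic hypersurface issued from the crease. We require $w=0$ for $x\ge\sigma_m$.

Set
$$a=-\log t,\qquad\kappa=a^{-1/2}.$$
We cut the region $\sigma<x<\sigma_m$ into two zones and parametrize each by a lifting $x=\Phi$.

**The inner zone.** For $0\le s\le1$, we set
$$Y=t^{\frac12-\frac s6}\kappa^{\frac s3},\qquad X=Y\big(1+(1-s)(h_+-1)\big),\qquad\Phi=\varphi(t,X,y),\qquad\omega=\frac t{Y^2}=(ta)^{s/3}.$$
The shock is $s=0$. The other boundary $\sigma_0:=\Phi|_{s=1}\approx t\kappa$ does not depend on the unknowns.

**The outer zone.** For $0\le\zeta\le\nu_m$, $\Phi$ is the piecewise affine function of $\zeta$ equal to $\sigma_j$ at $\zeta=\nu_j$, $0\le j\le m$. The label $X$ is defined by $\varphi(t,X,y)=\Phi$.

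Below, $\partial_t=-t^{-1}\partial_a$ and $\partial_y$ are taken at fixed $s$ or $\zeta$, and coefficients are evaluated at $(t,\Phi,y,v+w,\Phi_y)$. In both zones the equation reads
$$E:=\mathcal Tw+(M-\Phi_t)q=0,\qquad\mathcal Tw:=\partial_tw+B\cdot\partial_yw-S,\tag{1.7}$$
where $q=\partial_sw/\Phi_s$ or $q=\partial_\zeta w/\Phi_\zeta$.

### 1.4. A second formulation of the problem

Write $I\phi=\int_0^t\phi\,dt'$. Our unknown is $U=\big(e,(e_j)_{1\le j\le m},Z,W,(q_j)_{0\le j\le m}\big)$. It determines the fronts and the perturbation through
$$\sigma=t^{-1/2}I(t^{1/2}e),\qquad\sigma_j=t\lambda_j^*+Ie_j,\tag{1.8}$$
$$w=(3-\omega)^{-1}R_0^*Z+R'^*W\quad\text{in the inner zone},\tag{1.9}$$
$$\partial_\zeta w=\Phi_\zeta q,\qquad q=\sum_jR_jq_j,\qquad w|_{\zeta=\nu_m}=0\quad\text{in the outer zone}.\tag{1.10}$$

**The jump conditions.** The matrix $\bar M=\int_0^1M(z,u_-+\theta[u],\sigma_y)\,d\theta$ has a simple eigenvalue $\bar\lambda$ near $0$, with spectral projector $\bar\Pi$. Put
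$$\bar L=L'\big(z,\tfrac12(u_++u_-),\sigma_y\big)(\mathrm{Id}-\bar\Pi).$$
The kernel of $\bar L$ is the range of $\bar\Pi$. Both $\bar\lambda$ and $\bar L$ are analytic and symmetric in $u_\pm$, and they reduce to $\lambda_0$ and $L'$ when $u_+=u_-$. Since $\sigma_t=e-\sigma/2t$, condition (1.3) follows from
$$e=\bar\lambda+\frac\sigma{2t},\qquad\bar L[u]=0.\tag{1.11}$$

**The inner equation.** In the inner zone, (1.7) is equivalent to
$$\partial_sw=P:=\sum_jk_jR_jL_j\big(\partial_aw-tB\cdot\partial_yw+tS\big),\qquad k_j=\frac{\Phi_s}{t(\lambda_j-\Phi_t)}.\tag{1.12}$$

**The outer equation.** In (1.10) we decomposed the gradient into waves, as in John [Jo]. Differentiating $E$, in which the two terms containing $\Phi_{t\zeta}$ cancel, we get
$$\partial_\zeta E=\sum_jR_j\big(\Phi_\zeta\partial_tq_j+(\lambda_j-\Phi_t)\partial_\zeta q_j\big)+G,\tag{1.13}$$
where
$$G=\sum_j\big(\Phi_\zeta\partial_tR_j+(\lambda_j-\Phi_t)\partial_\zeta R_j+(\partial_\zeta\lambda_j)R_j\big)q_j+B\cdot\partial_y(\Phi_\zeta q)+\partial_\zeta B\cdot\partial_yw-\partial_\zeta S .$$

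### 1.5. Banach spaces of analytic functions

We now let $a$ and $y$ be complex, with $r=\operatorname{Re}a$ and $t^\beta=e^{-\beta a}$. We fix a small $\delta>0$ and then a large $r_0$. Constants denoted by $C$ depend on neither. For $0\leq s\leq 1$ set
$$d_1=r-r_0-r^{3/4}-sr^{2/3}-|\operatorname{Im}a|,\qquad d_2=r^2(\delta-|y|)-\Big(1+\frac s{10}\Big)r,$$
$$\mathcal O_s=\{r>r_0,\ d_1>0,\ d_2>0\},\qquad d=\min(1,d_1,d_2).$$
On these domains $|\arg a|<\pi/4$, $|\omega|\le1$ and $|t|^{1/2}\le|Y|\le|t|^{1/3}$. Also $|\arg(\kappa+\zeta)|<\pi/8$ for $\zeta\geq 0$.

An inner function is a measurable family, indexed by $s$, of holomorphic functions on $\mathcal O_s$. An outer function is a measurable family, indexed by $\zeta$, of holomorphic functions on $\mathcal O_1$. The unknown $e$ is defined on $\mathcal O_0$, and the $e_j$ on $\mathcal O_1$. With $\nabla=(\partial_a,a^{-2}\partial_y)$, let $\mathbb A^k$ be the Banach space with norm
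$$\|\phi\|_k=\sup\Big(\sum_{0\le i\le k}|\nabla^i\phi|+d^{1/2}|\nabla^{k+1}\phi|\Big),\qquad-1\le k\le2.$$
The supremum includes every value of $s$ or $\zeta$, so traces are defined.

**Lemma 1.2.**

1. For $k\ge0$, $\mathbb A^k$ is an algebra and $\nabla:\mathbb A^k\to\mathbb A^{k-1}$ is bounded. The space $\mathbb A^{-1}$ is a module over $\mathbb A^0$.
2. One has $d^{3/2}|\nabla^{k+2}\phi|\le C\|\phi\|_k$.
3. For $\beta>-1$ and $k\geq 0$, the map $I:t^\beta\mathbb A^{k-1}\to t^{\beta+1}\mathbb A^k$ is bounded.

*Proof.* The first point is Leibniz's rule. For the second, note that $d_1$ is uniformly Lipschitz in $a$, that $d_2$ is $r^2$-Lipschitz in $y$, and that
$$\partial_rd_2=2d_2/r+1+s/10.\tag{1.14}$$
For a small absolute $c$, the weight $d$ therefore varies by at most a factor $2$ on the polydisc of radii $cd$ and $cd/r^2$. Cauchy's inequality gives the claim.

For the third, we use an elementary inequality. If $d_h\ge\min(1,d+\mathsf gh)$ for $h\ge0$, and if $\varpi\ge0$, then
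$$\int\varpi\,d_h^{-1/2}dh+d^{1/2}\int\varpi\,d_h^{-3/2}dh\le2\int\varpi\,dh+\frac4{\mathsf g}\sup\varpi.\tag{1.15}$$
Now $t^{-\beta-1}I(t^\beta\phi)=\int_0^\infty e^{-(\beta+1)h}\phi(a+h,y)\,dh$, and along this path we may take $\mathsf g=1/2$. The derivatives of $\phi$ of order at most $k$ are bounded by $Cd_h^{-1/2}\|\phi\|_{k-1}$, and those of order $k+1$ by $Cd_h^{-3/2}\|\phi\|_{k-1}$. We apply (1.15) with $\varpi=(1+h)^{6}e^{-(\beta+1)h}$, where the polynomial accounts for the weight $a^{-2}$ in $\nabla$. ∎

We write $\phi=O_k(\mu)$ when $\|\phi/\mu\|_k\le C$. Two facts will be used without comment.

- If $\mu_1,\mu_2$ are products of real powers of $t$, $Y$, $a$, $\log a$ and $\kappa+\zeta$, with $|\mu_1|\le C|\mu_2|$, then $\mu_1=O_k(\mu_2)$. Indeed their logarithmic derivatives are bounded.
- Small elements of $\mathbb A^k$, $k\geq0$, may be substituted into convergent power series. Taylor expansions therefore hold in $\mathbb A^k$.

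### 1.6. Main theorems

**Theorem 1.3.** *Assume (H), and let $(\varphi,v)$ be an analytic cusp, normalized as in (1.4). There exist functions $\sigma<\sigma_1<\dots<\sigma_m$ of $(t,y)$, analytic for $t>0$, and a bounded weak solution $u$ of (1.1) in a full neighborhood of the origin, with the following properties.*

1. *The solution $u$ is given by the cusp for $t\le0$. For $t>0$ it is given by the left branch in $x<\sigma$, and by the right branch in $x>\sigma_m$. In between, it differs from the right branch by $O(t^{4/3})$.*
2. *For $t>0$, $u$ is locally Lipschitz on each side of $x=\sigma$. It is analytic away from this front and from the hypersurfaces $x=\sigma_j$, which are characteristic.*
3. *The Rankine–Hugoniot conditions (1.3) hold, and*
$$\sigma=O(t^2),\qquad[u]=2\sqrt t\,v_X(0,0,y)+O(t),\qquad\lambda_0(z,u_\mp,\sigma_y)-\sigma_t=\pm\sqrt t+O(t).$$
*In particular, $x=\sigma$ is a Lax shock.*

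The second theorem shows that analytic cusps arise from an open set of analytic initial data. Suppose that the fluxes do not depend on $z$. A *plane compression wave* is an analytic curve $V(X)$, $X\in\mathbb R$, with the following properties:

- its range is relatively compact in the state space, and (H) holds near each $(V(X),0)$;
- $L'(V,0)V'=0$;
- with $c(X)=\lambda_0(V(X),0)$, the derivative $c'$ attains its minimum $-1/T<0$ only at $X=0$, and $c'''(0)>0$.

We put $K=1+3T\sup_{j,X}|\lambda_j(V(X),0)|$.

**Theorem 1.4.** *Let $V$ be a plane compression wave and let $\rho>0$ be small. There exist $R,\varepsilon>0$ with the following property. Let $u_0$ be real-analytic, with a holomorphic extension satisfying*
$$|u_0(x,y)-V(x)|<\varepsilon\qquad\text{for }\operatorname{dist}(x,[-K,0])<\rho,\quad|y|<R .$$
*Then the local solution with data $u_0$ forms a crease at times $t_*(y)$ close to $T$, for $|y|<R/8$, and is classical for $t<t_*(y)$. Up to an affine change of coordinates, each point of the crease is an analytic cusp. Hence the solution continues near that point as in Theorem 1.3.*

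For the three-dimensional Euler equations, these data need not be symmetric, irrotational or isentropic. Mass, momentum and energy are all conserved across the shock. By the classical theory of weak shocks [La], the Lax inequalities imply the entropy inequality.

**Strategy of the proof.** In Section 2 we define a map $\Upsilon$ whose fixed points solve the problem. Section 3 estimates the liftings and the source terms, and Section 4 the transport operators. Both theorems are proved in Section 5.

## 2. Outline of the construction

We look for $U$ in the complex Banach space $\mathbb E$ defined by
$$e\in t^{3/4}\mathbb A^1,\qquad e_j\in t^{1/4}\mathbb A^0,\qquad Z\in t^{4/3}\mathbb A^1,\qquad W\in t^{17/12}\mathbb A^1,\qquad q_j\in t^{2/5}\mathbb A^0,$$
with the maximum of the corresponding norms. What matters in these exponents is the ordering $\frac43<1+\frac25<\frac{17}{12}<\frac32$.

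Let $\|U\|<1$, and define the fronts and $w$ by (1.8)–(1.10). We define $\Upsilon(U)=U^\sharp$ as follows. Section 3 will show that all these expressions make sense.

**The fronts.** We set
$$e^\sharp=\bar\lambda+\frac\sigma{2t},\qquad e_j^\sharp=\lambda_j|_{\zeta=\nu_j}-\lambda_j^*.\tag{2.1}$$

**The inner unknowns.** With $D=\partial_s+\frac a{3-s}\partial_a$, we solve
$$DZ^\sharp=\mathcal Z:=(3-\omega)L_0^*\Big(P+\frac a{3-s}\partial_aw\Big)-(D\omega)L_0^*w,\qquad\partial_sW^\sharp=L'^*P,\tag{2.2}$$
with
$$Z^\sharp|_{s=1}=(3-\omega)\,I\big(L_0^*\partial_tw-L_0\mathcal Tw-(\lambda_0-\Phi_t)q_0\big),\qquad W^\sharp|_{s=0}=W-\bar L[u].\tag{2.3}$$
At the interface, in (2.3) and in (2.5) below, $w$ and all coefficients are taken from the inner zone at $s=1$, while $q_0$ is taken at $\zeta=0$.

**The outer unknowns.** Define
$$b_0=\frac t{\Phi_\zeta}(\lambda_0-\Phi_t),\qquad b_j=\frac t{\Phi_\zeta}\Big(\lambda_j-\Phi_t-(\lambda_j-\Phi_t)|_{\zeta=\nu_j}\Big)\quad(j\ge1).$$
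Their models are $b_0^\circ=-(\kappa+\zeta)$ and $b_j^\circ=\nu_j-\zeta$. Let $\chi_j=b_j^\circ/b_j$, with $\chi_j=1$ where $b_j^\circ=0$. We solve
$$(-\partial_a+b_j^\circ\partial_\zeta)q_j^\sharp=\mathcal Q_j:=(\chi_j-1)\partial_aq_j-\chi_j\frac t{\Phi_\zeta}L_jG,\tag{2.4}$$
with the inflow conditions
$$q_j^\sharp|_{\zeta=0}=-\frac{L_j\mathcal Tw}{\lambda_j-\Phi_t}\quad(j\ge1),\qquad q_j^\sharp|_{\zeta=\nu_m}=0\quad(j<m).\tag{2.5}$$

**Lemma 2.1.** *At a fixed point of $\Upsilon$, (1.11) holds, the hypersurfaces $x=\sigma_j$ ($j\ge1$) are characteristic, $E=0$ in both zones, and $w$ is continuous across $x=\sigma_0$.*

*Proof.* The first two statements follow from (2.1) and (2.3). Since $Z=(3-\omega)L_0^*w$ and $W=L'^*w$, equations (2.2) give (1.12).

In the outer zone, the term subtracted in $b_j$ now vanishes. Thus (2.4) becomes
$$\Phi_\zeta\partial_tq_j+(\lambda_j-\Phi_t)\partial_\zeta q_j=-L_jG .$$
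At fixed $(a,y)$, the functions $q_j$ and $b_j^\circ\partial_\zeta q_j$ are bounded, so each $(\lambda_j-\Phi_t)q_j$ is Lipschitz in $\zeta$. Hence $E$ is Lipschitz in $\zeta$, and $\partial_\zeta E=0$ by (1.13). At $\zeta=\nu_m$ we have $w=0$, $\lambda_m=\Phi_t$ and $q_j=0$ for $j<m$. Therefore $E=0$.

Let $w^i$ and $w^o$ be the inner and outer traces on $x=\sigma_0$. Both solve
$$\mathcal Tw+\sum_j(\lambda_j-\Phi_t)R_j\,q_j|_{\zeta=0}=0,$$
the first by (2.3) and (2.5), and the second because $E=0$. Subtract the two equations, and let $\mathsf n=\|t^{-4/3}(w^i-w^o)\|_0$. Since $w^i\in t^{4/3}\mathbb A^1$, and $\varphi_X^{-1}=O_0(a^{1/3}t^{-2/3})$ on the interface, we find
$$\partial_t(w^i-w^o)=\mathsf n\,O_{-1}(t^{4/3-3/4}).$$
Both traces vanish as $r\to\infty$. Lemma 1.2 gives $\mathsf n\le Ce^{-r_0/4}\mathsf n$, so $\mathsf n=0$. ∎

## 3. Analytic estimates of the liftings and of the source terms

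Throughout this section, $\|U\|<1$.

### 3.1. The shock front

**Lemma 3.1.** *One has $e^\sharp=O_1(t)$ and $W^\sharp|_{s=0}=O_1(t^{3/2})$.*

*Proof.* Lemma 1.2 gives $\sigma=O_2(t^{7/4})$. Hence $\varsigma=O_2(t^{1/4})$ and $\sigma_y=O_1(t^{3/2})$. By (1.5),
$$h_\pm=\pm1+O_2(t^{1/4}),\qquad X_++X_-=\sigma/t+O_1(t).\tag{3.1}$$
By symmetry, $\bar\lambda$ is the mean of the two values $\lambda_0(z,u_\pm,\sigma_y)$, up to a term quadratic in $[u]=O_1(\sqrt t)$. By (1.2) and (1.4),
$$\lambda_0(z,u_\pm,\sigma_y)=\varphi_t(t,X_\pm,y)+O_1(t)=-X_\pm+O_1(t).\tag{3.2}$$
Thus $\bar\lambda=-\sigma/2t+O_1(t)$, which is the first claim.

Put $v_\pm=v(t,X_\pm,y)$. As $L'^*w=W$ and $\bar L=L'^*+O_1(\sqrt t)$, we have
$$W-\bar L[u]=-\bar L(z,v_+,v_-,\sigma_y)(v_+-v_-)+O_1(t^{1/2+4/3}).$$
Regard $X_\pm$ as independent variables in the first term on the right. That term is odd under their exchange. With $X_c=(X_++X_-)/2$, it is therefore
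$$-(X_+-X_-)\big(L'(z,v(X_c),\sigma_y)\,v_X(X_c)+O_1(t)\big).$$
Replacing $(\sigma,\sigma_y)$ by $(\varphi,\varphi_y)(X_c)$ in the bracket costs $O_1(t)$. After this replacement, (1.2) shows that $L'v_X$ is an analytic multiple of $\varphi_X(X_c)=O_1(t)$. ∎

### 3.2. The inner zone

Let $\mathfrak m=aY^3/t=a\,t^{(1-s)/2}\kappa^s$.

**Lemma 3.2.** *One has*
$$\mathcal Z=O_0(t^{4/3}\log a),\qquad L'^*P=O_0(\mathfrak m\,t^{17/12})+O_0(t^{3/2}),$$
$$Z^\sharp|_{s=1}=O_1(t^{7/5}),\qquad q_j^\sharp|_{\zeta=0}=O_0(t^{5/12})\quad(j\ge1).$$

*Proof.* **Step 1: the coefficients.** By (3.1), $X=Y(1+O_2(t^{1/4}))$. Hence
$$\varphi_X=Y^2\big(3-\omega+O_2(t^{1/4})\big),\qquad|3-\omega|\ge2,$$
$$\partial_s\log X=\frac a6+O_0(\log a),\qquad t\partial_t\log X=\frac{3-s}6+O_0(a^{-1}),\qquad\partial_y\log X=O_0(1).$$
All coefficients, in particular $L_j$ and $R_j$, differ from their starred values by $O_0(Y)$.

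We have $\Phi_s=\varphi_X\partial_sX$, $\Phi_t=\varphi_t+\varphi_X\partial_tX$ and $\Phi_y=\varphi_y+\varphi_X\partial_yX$. Since $w=O_1(t^{4/3})$, the first equation of (1.2) gives
$$t(\lambda_0-\Phi_t)=-X\varphi_X\big(t\partial_t\log X+O_0(t^{5/6})\big).$$
Moreover $\Phi_t=O_0(\kappa)$, so $\lambda_j-\Phi_t=\nu_j+O_0(\delta)$. Consequently
$$k_0=-\frac a{3-s}+O_0(\log a),\qquad k_j=O_0(\mathfrak m)\quad(j\ge1).\tag{3.3}$$

**Step 2: the singular source.** By (1.6), $S=O_0(Y^{-2}t^{4/3})$. On the crease, (1.2) shows that $v_X$ is a multiple of $R_0^*$. Since $\varphi_X$ and $\varphi_{Xy}$ vanish there,
$$L_0^*(D_uM\cdot R_0^*)v_X=D_u\lambda_0\cdot v_X=\varphi_{tX}=-1 .$$
With $w_0=L_0^*w$, it follows that
$$tL_0^*S=\frac\omega{3-\omega}w_0+O_0(t^{17/12}).\tag{3.4}$$

**Step 3: the two equations.** For $i\ne j$ we have $L_i^*R_j=O_0(Y)$, and $aYt^{4/3}=O_0(t^{3/2})$. Also $at\,\partial_yw=O_0(t^2)$. Thus (1.12), (3.3) and (3.4) yield
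$$L_0^*P=-\frac a{3-s}\Big(\partial_aw_0+\frac\omega{3-\omega}w_0\Big)+O_0(t^{4/3}\log a).$$
On the other hand, $D\omega=-\omega\big(\frac a{3-s}+O_0(\log a)\big)$. The terms of size $a$ in $\mathcal Z$ therefore cancel, which proves the first estimate. This cancellation is the reason for the factor $3-\omega$ in (1.9).

In $L'^*P$, the term $j=0$ is $O_0(aYt^{4/3})$. For $j\ge1$ we have $k_jtS=O_0(aYt^{4/3})$, and
$$L_j\partial_aw=L_j^*\partial_aw+O_0(Yt^{4/3})=O_0(t^{17/12}).\tag{3.5}$$
This proves the second estimate.

**Step 4: the interface.** At $s=1$ we have $S=O_0(a^{1/3}t^{2/3})$ and $(L_0^*-L_0)\partial_tw=O_0(t^{2/3})$. The integrand in (2.3) is thus $O_0(t^{2/5})$, and Lemma 1.2 gives the third estimate. The fourth follows from (3.5) and the same bound on $S$. ∎

### 3.3. The outer zone

**Lemma 3.3.** *One has $w=O_0(t^{7/5})$, $e_j^\sharp=O_0(t^{1/3})$ and $\mathcal Q_j=O_{-1}(\delta t^{2/5})$.*

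*Proof.* Both $\sigma_0/t$ and $\partial_t\sigma_0$ are of the form $\kappa(1+O_1(a^{-1}))$. For $j\geq 1$ we have $\sigma_j=t\lambda_j^*+O_1(t^{5/4})$, with $\lambda_j^*=\nu_j+O_1(\delta)$. Affine interpolation gives
$$\Phi=t(\kappa+\zeta)(1+O_1(\delta)),\qquad\Phi_t=(\kappa+\zeta)(1+O_0(\delta)),$$
$$\Phi_\zeta=t(1+O_1(\delta)),\qquad\Phi_{t\zeta}=1+O_0(\delta),\qquad\Phi_y,\ \Phi_{y\zeta}=O_0(t).$$

Write $X=\Phi^{1/3}h$, where $\Phi^{1/3}=t^{1/3}(\Phi/t)^{1/3}$. The equation $\varphi=\Phi$ becomes $h^3+O(t\Phi^{-2/3})=1$, which has a unique root near $1$. At $\zeta=0$ this root gives the inner label. We obtain
$$X=O_1(t^{1/3}),\qquad\varphi_X^{-1}=O_1(a^{1/3}t^{-2/3}),\qquad\partial_\zeta X=\Phi_\zeta/\varphi_X=O_1(a^{1/3}t^{1/3}).$$
Equation (1.10) is an ordinary differential equation in the algebra $\mathbb A^0$ with a small right-hand side. Picard iteration solves it, with $w,\partial_\zeta w=O_0(t^{7/5})$.

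Let $\Theta=(t,\Phi,y,v+w,\Phi_y)$ be the argument of the coefficients. The preceding bounds give
$$\Theta-\Theta^*=O_0(t^{1/3}),\qquad\partial_\zeta\Theta=O_0(t^{1/4}),\qquad t\partial_t\Theta=O_{-1}(t^{1/4}).$$
The estimate of $e_j^\sharp$ follows. So do $\lambda_0=O_0(t^{1/3})$ and $\partial_\zeta(\lambda_j-\Phi_t)=-1+O_0(\delta)$. Integrating the last relation from $\nu_j$ when $j\geq1$, we conclude that $\chi_j=1+O_0(\delta)$ for all $j$.

Finally, (1.6) gives $\partial_\zeta S=O_0(a^2t^{7/5-2/3})$. Every other term of $G$ is $O_{-1}(t^{1/4+2/5})$, because it contains at most one factor from $\mathbb A^{-1}$. Hence $G=O_{-1}(t^{1/2})$, and the bound on $\mathcal Q_j$ follows for large $r_0$. ∎

## 4. Analytic estimates for the transport equations

Going backward along the inner $\lambda_0$-characteristics multiplies $a$, and hence $\arg t$, by as much as $3/2$. This is why the width of $\mathcal O_s$ grows with $r$. The lower-order terms in $d_1$ and $d_2$ make every backward characteristic point strictly inward.

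**Proposition 4.1.** *Let $\beta>0$, and let $\|\cdot\|_{k,\beta}$ be the norm of $t^\beta\mathbb A^k$.*

1. *If $D\psi=a^{1/2}\phi$, then $\|\psi\|_{1,\beta}\le C\|\psi|_{s=1}\|_{1,\beta}+Cr_0^{-1/6}\|\phi\|_{0,\beta}$.*
2. *If $\partial_s\psi=\mathfrak m\phi+\tilde\phi$, then $\|\psi\|_{1,\beta}\le C\|\psi|_{s=0}\|_{1,\beta}+Cr_0^{-1/6}\|\phi\|_{0,\beta}+C\|\tilde\phi\|_{0,\beta}$.*
3. *If $(-\partial_a+b_j^\circ\partial_\zeta)\psi=\phi$, with inflow data $\psi_{\rm in}$ placed as in (2.5), then $\|\psi\|_{0,\beta}\le C\|\psi_{\rm in}\|_{0,\beta}+C\|\phi\|_{-1,\beta}$.*

*In each case, $\psi$ is the solution obtained by integration along backward characteristics.*

*Proof.* We check that $r$ does not decrease along these paths and that $d_1,d_2$ increase. Then the paths stay in the domains, and the boundary terms satisfy the stated bounds. The integrals are estimated by differentiating under the integral sign and using (1.15), as in Lemma 1.2.

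**Case 1.** The path is $a'=a(3-s)/(3-s')$, for $s'=s+h\le1$. It is linear in $a$, with a factor between $1$ and $3/2$. At each point of the path, for large $r_0$,
$$Dd_1=\frac{r-\frac34r^{3/4}-\frac23sr^{2/3}-|\operatorname{Im}a|}{3-s}-r^{2/3}\ge\frac{r^{3/4}}{12}-r^{2/3}\ge r^{2/3}.$$
By (1.14), $Dd_2\ge r/3-r/10\ge r^{2/3}$. The ratio of the weights satisfies $|t'/t|^\beta\le e^{-\beta rh/3}$. We use (1.15) with $\mathsf g=r^{2/3}$ and $\varpi=r^{1/2}e^{-\beta rh/3}$. Its right-hand side is $O(r^{-1/6})$.

**Case 2.** The path is $s'=s-h\ge0$, at fixed $a$. The functions $d_1$ and $d_2$ increase at the rates $r^{2/3}$ and $r/10$. Moreover
$$\sup_s|\mathfrak m|\le Cr^{1/2},\qquad\int_0^1|\mathfrak m|\,ds\le Cr^{-1/2}.$$
We use (1.15) with $\mathsf g=r^{2/3}$, taking $\varpi=|\mathfrak m|$ for $\phi$ and $\varpi=1$ for $\tilde\phi$.

**Case 3.** For $j\ge1$, the path is $\big(a+h,\ \nu_j+(\zeta-\nu_j)e^h\big)$. It is stopped when it leaves $[0,\nu_m]$. The stopping time is independent of $(a,y)$, and is infinite if $\zeta=\nu_j$. The proof of Lemma 1.2(3) applies, with the weight $e^{-\beta h}$.

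For $j=0$, the path solves
$$\frac{da'}{d\zeta'}=\frac1{\kappa(a')+\zeta'},\qquad\zeta\le\zeta'\le\nu_m,$$
and the integral term is $\int\phi\,da'$. Let $h$ be the arclength in the $a$-plane. The tangent makes an angle less than $\pi/8$ with the positive real axis, and $\cos\frac\pi8-\sin\frac\pi8>\frac12$. Hence $r$, $d_1$ and $d_2$ all increase at rate at least $1/2$.

At fixed $\zeta'$, the point $a'$ depends holomorphically on $a$, and
$$\Big|\log\frac{\partial a'}{\partial a}\Big|\le\int\frac{|\partial_a\kappa|}{|\kappa+\zeta'|}\,dh\le C\log(1+h).$$
We conclude by (1.15), with $\mathsf g=1/2$ and $\varpi=(1+h)^Ce^{-\beta h/2}$. ∎

## 5. Existence of the shock

### 5.1. An invariant ball

**Proposition 5.1.** *If $\delta$ is small and $r_0$ is then large, $\Upsilon$ maps the open unit ball of $\mathbb E$ into the ball of radius $1/8$.*

*Proof.* We measure each component in its own norm. Lemmas 3.1 and 3.3 give
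$$\|e^\sharp\|\le Ce^{-r_0/4},\qquad\|e_j^\sharp\|\le Ce^{-r_0/12}.$$
Proposition 4.1 and Lemmas 3.1–3.3 give
$$\|Z^\sharp\|\le C\big(e^{-r_0/15}+r_0^{-1/6}\big),\qquad\|W^\sharp\|\le C\big(e^{-r_0/12}+r_0^{-1/6}\big),\qquad\|q_j^\sharp\|\le C\big(e^{-r_0/60}+\delta\big).$$
All these quantities are less than $1/8$ for a suitable choice of $\delta$ and $r_0$. ∎

### 5.2. Contraction and proof of Theorem 1.3

The map $\Upsilon$ is built from bounded linear operators, products, convergent power series and the solution operator of (1.10). It is therefore holomorphic. By Proposition 5.1 and Cauchy's inequality, its differential has norm at most $1/4$ on the closed ball of radius $1/2$. It has a unique fixed point there. Since $\Upsilon$ commutes with $U(a,y)\mapsto\overline{U(\bar a,\bar y)}$, this fixed point is real for real $(a,y)$.

The domains contain all real points with $|y|<\delta/2$ and $t>0$ small. At such points $\Phi_s>0$ and $\Phi_\zeta>0$, so the two zones parametrize $\sigma\le x\le\sigma_m$. We define $u$ as in Section 1.3.

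By Lemma 2.1, $u$ is a locally Lipschitz solution on each side of the shock and satisfies (1.3). It is thus a weak solution away from the crease. The crease has codimension two and $u$ is bounded, so cutting off a neighborhood of radius $\eta$ produces an error $O(\eta)$ in the weak formulation. Hence $u$ is a weak solution in a full neighborhood of the origin.

Away from $\zeta=\nu_j$, $j\geq1$, equation (1.7) can be solved for $\partial_sw$ or $\partial_\zeta w$, and $w$ is holomorphic in $(a,y)$. Solutions that are $C^1$ in the evolution variable and holomorphic in the others are locally determined by their Cauchy data [Ni]. So $w$ coincides locally with the Cauchy–Kowalevskaya solution. It is therefore analytic, also across the noncharacteristic interface $x=\sigma_0$.

Finally, $e=e^\sharp=O(t)$ gives $\sigma=O(t^2)$, $\sigma_t=O(t)$ and $X_\pm=\pm\sqrt t+O(t)$. The expansion of $[u]$ follows, and that of $\lambda_0-\sigma_t$ follows from (3.2). For $j\ge1$, $\lambda_j-\sigma_t$ is close to $\nu_j>0$ on both sides. These are the Lax inequalities. ∎

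### 5.3. Formation of the cusp and proof of Theorem 1.4

The plane wave is the solution $\varphi^0=X+tc(X)$, $v^0=V(X)$ of (1.2). We solve (1.2) near it, with the data $\varphi=X$, $v=u_0$.

**Step 1: a time function.** Let $\tau=te^{\eta X}$ and $\tau_1=T+\eta^2$, with $\eta>0$ small. Consider the region $0\le\tau\le\tau_1$, $-K-1\le X\le1$. There $t\le T+C(\eta|X|+\eta^2)$, and
$$\varphi^0_X\ge1-t/T+c_0tX^2$$
for some $c_0>0$. Hence $\varphi_X^0\ge-C\eta^2$, and the set $\{\varphi^0_X\le0\}$ lies within $O(\eta)$ of $(t,X)=(T,0)$. Separating the cases $t\le T/2$ and $t\ge T/2$, we see that
$$\varphi^0_X+\eta t(\lambda_j-\lambda_0)>0\qquad(j\ge1).$$
The level sets of $\tau$ are therefore noncharacteristic for (1.2). In the variables $(\tau,X)$, the characteristic speeds of the plane wave are $0$ and
$$\gamma_j=\frac{e^{-\eta X}(\lambda_j-\lambda_0)}{\varphi_X^0+\eta t(\lambda_j-\lambda_0)}>0 .$$

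Let $\bar X(\tau)$ solve $\bar X'=\max_j\gamma_j$ with $\bar X(\tau_1)=0$, and put $J_\tau=[\bar X(\tau),0]$. This family of intervals is invariant under all backward characteristic flows. Outside $\{\varphi_X^0\le0\}$, the curve $\bar X$ is a physical characteristic of the plane wave. So $|\bar X|\le3T\sup|\lambda_j|+O(\eta)<K$. We now fix $\eta$.

**Step 2: the perturbation.** Set $y=Ry'$ and
$$\Psi=\big(\varphi-\varphi^0,\ (L_j(V,0)(v-V))_{0\le j\le m}\big),$$
with frames chosen analytically in $X$. We solve (1.2) for $\partial_\tau\Psi$. Since $\mathcal Dv^0=0$, the result is
$$\partial_\tau\Psi+\Gamma\partial_X\Psi=\mathcal C\Psi+\mathcal C'\cdot R^{-1}\partial_{y'}\Psi+\mathcal N\big(\tau,X,\Psi,\partial_X\Psi,R^{-1}\partial_{y'}\Psi\big).\tag{5.1}$$
Here $\Gamma$ is diagonal with entries $0$ and $\gamma_j$, and $\mathcal C,\mathcal C'$ are analytic in $(\tau,X)$. The function $\mathcal N$ is analytic and at least quadratic in its last three arguments.

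Take $\rho'\le\rho/2$ so small that these functions are holomorphic within distance $2\rho'$ of $[-K,0]$. Let $\Lambda=1+\sup|\partial_X\gamma_j|$ on that neighborhood. Define $\mathbb A^0$ and $\mathbb A^1$ as before, now with $\nabla=(\partial_X,\partial_{y'})$, with the real parameter $\tau$, and with
$$d=\min\Big(\rho'e^{-\Lambda\tau}-\operatorname{dist}(X,J_\tau),\ \frac12-\frac\tau{4\tau_1}-|y'|\Big).$$
By Gronwall's inequality and the invariance of $J_\tau$, $d$ increases at a fixed positive rate along the complex backward characteristics of $\Gamma$. By (1.15), integration along them is bounded from $\mathbb A^0$ to $\mathbb A^1$.

Multiply the norms by $e^{-\mu\tau}$. Since $\mathcal C\Psi\in\mathbb A^1$, its integral has norm at most $C\mu^{-1}\|\Psi\|_1$. We fix $\mu$ large, then take $R$ large, then a small ball in $\mathbb A^1$, and finally $\varepsilon$ small. The integral form of (5.1) is a contraction of that ball. Its solution is $O(\varepsilon)$, and it is analytic in $\tau$ by the argument of Section 5.2.

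**Step 3: the crease.** By Cauchy's inequalities and (5.1), $(\varphi,v)$ is $C^4$-close to the plane wave near $(T,0)$, uniformly for $|y|<R/8$. At that point $\varphi^0_{Xt}=-1/T$, $\varphi^0_{XX}=0$ and $\varphi^0_{XXX}=Tc'''(0)>0$. The implicit function theorem gives an analytic crease $(t_*(y),X_*(y))$, on which $\varphi_{Xt}<0<\varphi_{XXX}$.

For $t<t_*(y)$ we have $\varphi_X>0$. This follows from these signs near the crease, and from the positivity of $\varphi^0_X$ elsewhere. So the solution is classical there.

At a point of the crease, $\varphi_y$ and $\nabla t_*$ are small. Subtracting linear functions of $y$ from $x$ and $t$ makes $\varphi_y$ and $\varphi_{Xy}$ vanish there, and preserves (H). After a translation, Definition 1.1 is satisfied. ∎

## 6. Conclusion and perspectives

We have constructed the shock, with all its jump conditions and accompanying weak discontinuities, near any generic analytic singularity of an extreme field. This covers both acoustic families of gas dynamics in any dimension.

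The result has three limitations. First, the lifespan depends on analytic norms, so data that are only smooth are not covered. Reaching them by approximation would require Sobolev estimates that are uniform as the shock strength tends to zero. Second, uniqueness is proved only within the ball of Section 5.2. Third, for an intermediate field, waves cross the inner zone in both directions, and the domains $\mathcal O_s$ are no longer invariant under the backward flows.

## References

[AS] L. Abbrescia, J. Speck, The emergence of the singular boundary from the crease in 3D compressible Euler flow, arXiv:2207.07107.

[Al] S. Alinhac, Explosion géométrique pour des systèmes quasi-linéaires, *Amer. J. Math.* 117 (1995).

[BG] M. S. Baouendi, C. Goulaouic, Remarks on the abstract form of nonlinear Cauchy–Kovalevsky theorems, *Comm. Partial Differential Equations* 2 (1977).

[BDSV] T. Buckmaster, T. Drivas, S. Shkoller, V. Vicol, Simultaneous development of shocks and cusps for 2D Euler with azimuthal symmetry from smooth data, *Ann. PDE* 8 (2022).

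[BSV] T. Buckmaster, S. Shkoller, V. Vicol, Shock formation and vorticity creation for 3D Euler, *Comm. Pure Appl. Math.* 76 (2023).

[CD] S. Chen, L. Dong, Formation and construction of shock for $p$-system, *Sci. China Ser. A* 44 (2001).

[Ch1] D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*, EMS, 2007.

[Ch2] D. Christodoulou, *The Shock Development Problem*, EMS, 2019.

[CL] D. Christodoulou, A. Lisibach, Shock development in spherical symmetry, *Ann. PDE* 2 (2016).

[EFM] A. Enciso, A. J. Fernández, D. Meyer, Vortex-sheet desingularization for three-dimensional ideal fluids, arXiv:2607.19233.

[FM] J. Francheteau, G. Métivier, Existence de chocs faibles pour des systèmes quasi-linéaires hyperboliques multidimensionnels, *Astérisque* 268 (2000).

[Ha] E. Harabetian, A convergent series expansion for hyperbolic systems of conservation laws, *Trans. Amer. Math. Soc.* 294 (1986).

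[IKS] B. Ingimarson, I. Kukavica, M. Sammartino, Persistence of conormal analyticity for the Euler equations in the half-space, arXiv:2610.14408.

[Jo] F. John, Formation of singularities in one-dimensional nonlinear wave propagation, *Comm. Pure Appl. Math.* 27 (1974).

[La] P. D. Lax, Shock waves and entropy, in *Contributions to Nonlinear Functional Analysis*, Academic Press, 1971.

[Le] M.-P. Lebaud, Description de la formation d'un choc dans le $p$-système, *J. Math. Pures Appl.* 73 (1994).

[LS] J. Luk, J. Speck, The stability of simple plane-symmetric shock formation for three-dimensional compressible Euler flow with vorticity and entropy, *Anal. PDE* 17 (2024).

[Ma] A. Majda, The existence of multi-dimensional shock fronts, *Mem. Amer. Math. Soc.* 43 (1983).

[Ni] T. Nishida, A note on a theorem of Nirenberg, *J. Differential Geom.* 12 (1977).

[Pi] O. Pierre, Analytic current-vortex sheets in incompressible magnetohydrodynamics, arXiv:1603.05114.

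[SV] S. Shkoller, V. Vicol, The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions, *Invent. Math.* 237 (2024).

[Wa] W. Walter, An elementary proof of the Cauchy–Kowalevsky theorem, *Amer. Math. Monthly* 92 (1985).

[Yi] H. Yin, Formation and construction of a shock wave for 3-D compressible Euler equations with the spherical initial data, *Nagoya Math. J.* 175 (2004).

[YZ] H. Yin, L. Zhu, Formation and construction of a multidimensional shock wave for the first-order hyperbolic conservation law with smooth initial data, *SIAM J. Math. Anal.* 54 (2022).
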